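# Sparsified trace estimation: Counting spanning trees and arborescences in $\widetilde O(m)+n^{3/2+o(1)}$ time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spanning trees of an undirected expander with $n$ vertices and $m$ edges can be counted to relative error $\varepsilon$ in $\widetilde O(m+n^{3/2}/\varepsilon)$ time. For general graphs, the known algorithms are polynomially slower unless the graph is very sparse. This paper removes the expansion hypothesis, with runtime $\widetilde O(m)+n^{3/2+o(1)}/\varepsilon$ for polynomially bounded weights. The same runtime holds for arborescences of Eulerian digraphs and for determinants of nonsymmetric, strictly diagonally dominant integer matrices. The main tool is a trace estimator based on repeated sparsification, whose error decays as $1/K$ with the work budget $K$, compared with $1/\sqrt K$ for Monte Carlo.

## 1. Introduction

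This paper studies how quickly one can approximate the number $\tau$ of spanning trees of a graph. By the matrix-tree theorem, $\tau$ is a minor of the Laplacian matrix. We seek $\log\tau$ to additive error $\varepsilon$, which is demanding because $\log\tau$ is typically of order $n$ or larger.

The classical randomized approach expands a log-determinant into traces of matrix products and estimates each trace by Algorithm 1.1 [1, 16, 17].

> **Algorithm 1.1** (Classical estimation of $\operatorname{tr}(A_1\cdots A_q)$)
> 1. Draw independent uniform sign vectors $g_1,\dots,g_K\in\{\pm1\}^N$.
> 2. Return $K^{-1}\sum_k g_k^TA_1\cdots A_qg_k$.

Even when every factor is a contraction, the error can be of order $\sqrt{N/K}$. Constant error then takes about $N$ passes through the matrices, which is at least quadratic time.

Weare and Webber [26] showed how to beat the Monte Carlo rate when solving linear systems. At every multiplication, they keep the large entries of the iterate exactly and replace the small entries by an unbiased sparse approximation. A $1$-norm contraction keeps the random errors from growing. We carry this principle over to traces and call the result "sparsified trace estimation" (STE).

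In Algorithm 1.2, a factor is *stored* if we have a list of its nonzero entries. It is *implicit* if we can only multiply it by vectors. The matrix $M^\sharp$ keeps the entries of $M$ with magnitude at least $K^{-1/2}$, and $M^\flat=M-M^\sharp$.

> **Algorithm 1.2** (Sparsified estimation of $\operatorname{tr}(A_1\cdots A_q)$)
> 1. For each implicit $A_j$, recover a sparse matrix $S_j$ that approximates its large entries (Lemma 5.1). For each stored $A_j$, set $S_j=A_j$.
> 2. Set $H_0=I$ and $H_j=(H_{j-1}S_j^\sharp)^\sharp$ for $j=1,\dots,q$.
> 3. Estimate the contribution of the entries dropped in step 2 by sampling paths (Lemma 5.2).
> 4. Estimate the contribution of each remainder $A_j-S_j$ by repeated random sparsification of the other factors (Lemma 5.3).
> 5. Return $\operatorname{tr}H_q$ plus the estimates from steps 3 and 4.

STE improves on Algorithm 1.1 in two ways.

- *Accuracy:* The error is $O(\sqrt{qN}/K)$, so a budget of about $\sqrt N$ gives constant error.
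- *Speed:* The number of passes through a stored factor does not grow with $K$, up to logarithmic factors. This lets us treat dense graphs.

The guarantee requires the entrywise absolute values of the factors to be contractions. We will show that the matrices arising from Laplacians meet this requirement up to logarithmic factors, however ill-conditioned the graph is. The outcome is an $\widetilde O(m)+n^{3/2+o(1)}/\varepsilon$ counting algorithm (Theorem 3.1).

### 1.1. Plan for paper

Section 2 states the error bound for STE, and section 3 states its consequences for counting. Section 4 discusses related algorithms. Section 5 proves the error bound, and section 6 proves the counting results.

### 1.2. Notation

Matrices are real. We write $\|M\|$ for the spectral norm, $\|M\|_F$ for the Frobenius norm, $M^+$ for the pseudoinverse, and $\operatorname{nnz}(M)$ for the number of nonzero entries. The all-ones vector is $\mathbf 1$ and the basis vectors are $e_a$.

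The matrix $|M|$ holds the absolute values of the entries of $M$, and $\|M\|_{\rm abs}=\|\,|M|\,\|$. This norm is submultiplicative, is monotone in $|M|$, and lies between $\|M\|$ and $\|M\|_F$. If $M$ is $N\times N$ and $\|M\|_{\rm abs}\le1$, then
$$\mathbf 1^T|M|\mathbf 1\le N,\qquad \|\,|M|\mathbf 1\|^2\le N,\qquad \|\,|M|^T\mathbf 1\|^2\le N.\tag{1.1}$$

Runtimes count exact arithmetic operations and uniform random draws. The symbol $\widetilde O$ hides powers of the logarithms of the parameters. "With high probability" means with failure probability below any fixed inverse polynomial in $n$. An algorithm that exceeds its stated runtime is stopped and counted as failing.

## 2. Main error bound for STE

The following theorem is proved in section 5.

**Theorem 2.1** (Main error bound). *Let $A_1,\dots,A_q$ be $N\times N$ matrices with $\|A_j\|_{\rm abs}\le1$. Suppose the stored factors have $z$ nonzero entries in total, and each implicit factor can be multiplied by a vector in time $c$. For any $K\ge1$ and $\rho\in(0,1)$, STE followed by a median of repetitions returns $\hat t$ satisfying*
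$$|\hat t-\operatorname{tr}(A_1\cdots A_q)|\le \frac{7\sqrt{qN}}{K}$$
*with probability at least $1-\rho$. The runtime is $\widetilde O(qz+q^3K(N+c))$.*

The theorem needs no symmetry, sign pattern, or bound on the number of entries per row. It extends to log-determinants, and cancellation between signs reduces the number of terms needed.

**Corollary 2.2** (Log-determinants). *Let $Y$ be implicit with multiplication time $c$, and let $\Gamma$ be stored. Suppose we know bounds*
$$\|Y\|_{\rm abs}\le\Lambda_1,\qquad\|\Gamma\|_{\rm abs}\le\Lambda_2,\qquad\|Y\Gamma\|\le\delta\le\tfrac12 .$$
*For $\eta\in(0,1)$, put $\Lambda=\max\{1,\Lambda_1\Lambda_2\}$ and $r=\lceil\log(2N/\eta)/\log(1/\delta)\rceil$. Then $\log\det(I+Y\Gamma)$ can be estimated to additive error $\eta$, with probability at least $1-\rho$, in time*
$$\widetilde O\bigl(\operatorname{nnz}(\Gamma)+\Lambda^rN^{1/2}(N+c)/\eta\bigr).$$

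*Proof.* We have $\log\det(I+Y\Gamma)=\sum_{p\ge1}(-1)^{p+1}\operatorname{tr}((Y\Gamma)^p)/p$. The terms with $p>r$ contribute at most $N\delta^r\le\eta/2$.

For each $p\le r$, apply Theorem 2.1 to $2p$ factors alternating between $Y/\Lambda_1$ and $\Gamma/\Lambda_2$, with failure probability $\rho/r$. The $p$th term of the series has error at most $10\Lambda^r\sqrt N/K$. Take $K=20r\Lambda^r\sqrt N/\eta$, and note that $r=O(\log(2N/\eta))$. ∎

## 3. The spanning tree problem

Consider a connected digraph with $n$ vertices and $m$ arcs, with no loops or parallel arcs. The arc weights $w(a,b)$ lie in $[1,W]$, where $W=n^{O(1)}$. The Laplacian has entries
$$L(a,a)=\sum_bw(a,b),\qquad L(a,b)=-w(a,b)\quad(a\ne b).$$
The digraph is *Eulerian* if the incoming and outgoing weights agree at each vertex. In that case $L\mathbf 1=L^T\mathbf 1=0$, and the *energy* is
$$\mathcal E(x)=x^TLx=\tfrac12\sum_{a,b}w(a,b)\,(x(a)-x(b))^2 .$$

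All principal $(n-1)\times(n-1)$ minors of an Eulerian Laplacian have the same value $\tau(L)$. This value is the total weight of the spanning arborescences with a given root. The product of the nonzero eigenvalues of $L$ is $n\tau(L)$. An undirected graph is the special case $w(a,b)=w(b,a)$, where $\tau(L)$ is the total weight of the spanning trees.

### 3.1. History of approximate tree counting

Exact computation takes $O(n^\omega)$ operations, where $\omega<2.38$ is the matrix multiplication exponent. Durfee, Peebles, Peng, and Rao [10] gave a faster approximation algorithm by constructing determinant-preserving sparsifiers with about $n^{3/2}$ edges. The subsequent progress is shown below.

| Algorithm | Graphs | Runtime |
|---|---|---|
| Durfee et al. [10] | undirected | $\widetilde O(n^2\varepsilon^{-2})$ |
| Chu et al. [4] | undirected | $m^{1+o(1)}+n^{15/8+o(1)}\varepsilon^{-7/4}$ |
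| Li and Sachdeva [18] | undirected expanders | $\widetilde O(m+n^{3/2}\varepsilon^{-1})$ |
| Liu, Peng, and Yang [20] | undirected | $\widetilde O(m^{3/2}\varepsilon^{-1})$ |

To our knowledge, these are the best earlier bounds. They leave open whether a runtime of about $m+n^{3/2}$, matching the size of the sparsifiers, is possible without expansion. For directed graphs, we know of no earlier subquadratic algorithm.

### 3.2. Faster counting by STE

The next theorem resolves the question up to a subpolynomial factor. It and its corollary are proved in section 6.

**Theorem 3.1** (Counting trees and arborescences). *Let $L$ be the Laplacian of a connected undirected graph or Eulerian digraph with weights in $[1,n^{O(1)}]$, and let $\varepsilon\in(0,1)$. With high probability, $\log\tau(L)$ can be estimated to additive error $\varepsilon$ in time*
$$\widetilde O(m)+\frac{n^{3/2}}{\varepsilon}\exp\Bigl(O\bigl(\sqrt{\log n\,\log\log n}\bigr)\Bigr).\tag{3.1}$$
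*It can also be estimated to the same accuracy in time $\widetilde O(mn^{1/2}/\varepsilon)$.*

The first bound improves both exponents in the second term of [4]. It is nearly linear in the input size when $\varepsilon$ is constant and $m\ge n^{3/2+\Omega(1)}$. The second bound is never worse than [20], up to logarithmic factors. By the BEST theorem, both bounds also apply to counting the Eulerian circuits of an unweighted digraph.

**Corollary 3.2** (Diagonally dominant matrices). *Let $M$ be an $n\times n$ integer matrix with $m$ nonzero entries of magnitude $n^{O(1)}$. Suppose $M(a,a)>\sum_{b\ne a}|M(a,b)|$ for every $a$. With high probability, $\log\det M$ can be estimated to additive error $\varepsilon$ in time (3.1).*

The algorithm behind (3.1) has three steps.

1. Construct a sparse Eulerian Laplacian $L_0$ close to $L$, together with a factorization $L-L_0=C^T\Gamma C$ in which $\Gamma$ has dimension $\widetilde O(n)$.
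2. Estimate $\log\tau(L_0)$ by applying STE to the resolvents of $L_0$.
3. Estimate $\log\tau(L)-\log\tau(L_0)=\log\det(I+CL_0^+C^T\Gamma)$ by applying STE again.

The sparsifier $L_0$ need not preserve the determinant, because step 3 measures the discrepancy.

## 4. Related algorithms

### 4.1. Repeated sparsification

Repeated random sparsification of iterates was developed by Lim and Weare [19], and its faster-than-Monte Carlo convergence was proved in [26]. Three ideas come from [26]: exact preservation of large entries, control of the remainder by a $1$-norm, and a martingale analysis of successive sparsifications. We sample with replacement instead of using pivotal sampling, which would require a pass through the matrix for each draw.

Deterministic truncation has recently been analyzed for eigenvalue problems [15]. Combining a truncated computation with random walks, as in Lemma 5.2, is familiar from bidirectional PageRank estimation [21].

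### 4.2. Trace estimation and sparse recovery

Hutch++ [22] subtracts a low-rank approximation before estimating a trace. That does not help for products with flat spectra, and STE subtracts a sparse approximation instead. Lemma 5.1 is a variant of CountSketch [2] with bit testing [9]. The pairwise independent vectors in Lemma 5.3 go back to Goldreich and Levin [13]. Approximate sparsity of inverse Laplacians has been used for effective resistances in expanders [11, 18].

### 4.3. Localization of electrical flows

Schild, Rao, and Srivastava [24] proved that the transfer current matrix of an undirected graph satisfies $\|\cdot\|_{\rm abs}=O(\log^2n)$. Liu, Peng, and Yang [20] used this fact to count trees by deleting batches of weakly correlated edges. Their work is the closest to ours.

Proposition 6.1 extends localization to Eulerian digraphs and to any family of edges whose energy is dominated by that of the digraph. Its proof adapts the heat kernel and entropy argument of Gurel-Gurevich, Nachmias, and Sachdeva [14] for undirected graphs. The sampling and patching in Proposition 6.2 follow Cohen et al. [6].

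### 4.4. Other subquadratic counting algorithms

Quadratic barriers in approximate counting have also been broken for knapsack solutions [12] and for spin systems [3]. The latter work likewise relies on estimators that beat the Monte Carlo rate, but it uses perfect marginal samplers.

## 5. Sparsified trace estimation: design and analysis

This section analyzes the steps of Algorithm 1.2 in order. We round $K$ up to a power of two.

### 5.1. Recovering the large entries

**Lemma 5.1** (Sparse approximation). *Let $A$ be implicit with $\|A\|_{\rm abs}\le1$. In time $\widetilde O(K(N+c))$, we can compute a matrix $S$ with $\widetilde O(NK)$ nonzero entries such that, with probability at least $1-\rho$,*
$$|S|\le|A|\ \text{ entrywise},\qquad\|A-S\|_F^2\le N/K .$$

*Proof.* Perform $\nu=O(\log(N/\rho))$ independent rounds, with $\nu$ divisible by four. In each round, give every column index $b$ an independent uniform bucket $h(b)\in\{1,\dots,16K\}$ and sign $\sigma(b)$. For each bucket $k$, multiply $A$ by $x_k=\sum_{h(b)=k}\sigma(b)e_b$. For each bit position $i$, also multiply $A$ by $x_{k,i}$, the restriction of $x_k$ to the indices whose $i$th bit is one.

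Fix a row $a$, with entries $y(b)=A(a,b)$ and $1$-norm $\lambda_a$. Call a round *good* for $(a,b)$ if the other indices in the bucket of $b$ have total magnitude $\sum|y(b')|\le\lambda_a/(2K)$. By Markov's inequality, a round is good with probability at least $7/8$.

In each round, bucket $k$ nominates one index for row $a$. The $i$th bit of this index is one exactly when
$$|(Ax_{k,i})(a)|>|(Ax_k-Ax_{k,i})(a)|.$$
If $|y(b)|>\lambda_a/(2K)$, then $b$ is nominated in every good round.

Each round also supplies the estimate $\sigma(b)(Ax_{h(b)})(a)$ of $y(b)$. Its error is symmetrically distributed, and it is at most $\lambda_a/(2K)$ in a good round. Let $\mathcal I_{ab}$ be the interval from the $(\nu/4)$th smallest estimate to the $(\nu/4)$th largest. By Hoeffding's inequality, the following hold for all pairs $(a,b)$, except with probability $3N^2e^{-\nu/32}\le\rho$.

- At least $\nu/4$ estimates are at most $y(b)$, and at least $\nu/4$ are at least $y(b)$. Hence $y(b)\in\mathcal I_{ab}$.
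- Fewer than $\nu/4$ rounds are not good. Hence all of $\mathcal I_{ab}$ is within $\lambda_a/(2K)$ of $y(b)$.

If $b$ is nominated for row $a$, let $S(a,b)$ be the point of $\mathcal I_{ab}$ closest to zero. Otherwise, set $S(a,b)=0$. In both cases, $S(a,b)$ lies between $0$ and $y(b)$, and
$$|y(b)-S(a,b)|\le\min\{|y(b)|,\ \lambda_a/(2K)\}.$$
The square error in row $a$ is therefore at most $\lambda_a^2/(2K)$. Sum over the rows using (1.1). Each row has at most $16K\nu$ nominations, which gives the runtime. ∎

### 5.2. Products of stored matrices

**Lemma 5.2** (Stored products). *Let $S_1,\dots,S_q$ be stored, with $\|S_j\|_{\rm abs}\le1$ and $z'$ nonzero entries in total. There is an unbiased estimator of $\operatorname{tr}(S_1\cdots S_q)$ with variance at most $2qN/K^2$ and runtime $\widetilde O(qz'+q^2NK)$.*

*Proof.* Set $H_0=I$, $X_j=H_{j-1}S_j^\sharp$, and $H_j=X_j^\sharp$. By induction, $\|H_j\|_{\rm abs}\le\|X_j\|_{\rm abs}\le1$.

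Each nonzero scalar product in the multiplication $H_{j-1}S_j^\sharp$ has magnitude at least $1/K$. By (1.1), these magnitudes sum to at most $N$. Thus there are at most $NK$ such products, and $X_j$ is computed exactly in $\widetilde O(NK)$ time.

The identity $H_{j-1}S_j=H_j+X_j^\flat+H_{j-1}S_j^\flat$ telescopes to
$$\operatorname{tr}(S_1\cdots S_q)=\operatorname{tr}H_q+\sum_{j=1}^q\Bigl[\operatorname{tr}(S_{j+1}\cdots S_qX_j^\flat)+\operatorname{tr}(S_{j+1}\cdots S_qH_{j-1}S_j^\flat)\Bigr].$$
Each of the $2q$ correction terms has the form $\operatorname{tr}(B_1\cdots B_kF)$ with $k\le q$. Here all the matrices are stored, $\|B_i\|_{\rm abs}\le1$, and every entry of $F$ has magnitude below $K^{-1/2}$.

To estimate such a term, put $Z=\mathbf 1^T|B_1|\cdots|B_k|\mathbf 1\le N$. The term vanishes if $Z=0$. Otherwise, draw a path $(a_0,\dots,a_k)$ with probability $Z^{-1}\prod_i|B_i(a_{i-1},a_i)|$ and record
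$$Z\cdot\operatorname{sign}\Bigl(\prod_iB_i(a_{i-1},a_i)\Bigr)\cdot F(a_k,a_0).$$
This value is unbiased and has magnitude at most $NK^{-1/2}$. The average of $NK$ independent values has variance at most $N/K^2$.

To draw the paths, precompute the vectors $v_i=|B_{i+1}|\cdots|B_k|\mathbf 1$. Choose $a_0$ proportionally to $v_0$, and then choose each $a_i$ proportionally to $|B_i(a_{i-1},\cdot)|\,v_i(\cdot)$. Tables of partial sums take $\widetilde O(z'+NK+qN)$ time to build, after which a path takes $\widetilde O(q)$ time. Use independent samples for the $2q$ terms. ∎

### 5.3. Repeated random sparsification

The remainder $A-S$ is dense and implicit, but its Frobenius norm is small. We can therefore afford to sparsify the other factors very aggressively.

**Lemma 5.3** (Remainder bound). *Let $T=A-S$, where $A$ is implicit, $S$ is stored, and $\|T\|_F^2\le N/K$. Let $B_1,\dots,B_k$, with $k\le q$, be stored or implicit with $\|B_i\|_{\rm abs}\le1$. Suppose the stored matrices have $z'$ nonzero entries in total. There is an unbiased estimator of $\operatorname{tr}(B_1\cdots B_kT)$ with variance at most $9N/K^2$ and runtime $\widetilde O(z'+qK(qN+c))$.*

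*Proof.* For stored $B$, define a random matrix $\phi(B)$ with independent columns. If column $b$ has $1$-norm $\lambda_b>0$, draw $s_b=\lceil q\lambda_b^2\rceil$ independent row indices $a$ with probabilities $|B(a,b)|/\lambda_b$. Replace the column by the average of the vectors $\lambda_b\operatorname{sign}(B(a,b))e_a$. Then $\mathbb E\phi(B)=B$, and (1.1) bounds the number of draws by $(q+1)N$.

Since $\lambda_b^2/s_b\le1/q$, every fixed matrix $X$ satisfies
$$\mathbb E\|\phi(B)X\|_F^2\le\|BX\|_F^2+\sum_b\frac{\lambda_b^2}{s_b}\|X(b,\cdot)\|^2\le\Bigl(1+\frac1q\Bigr)\|X\|_F^2,\tag{5.1}$$
$$\operatorname{Var}\bigl[\operatorname{tr}(\phi(B)X)\bigr]\le\sum_b\frac{\lambda_b^2}{s_b}\max_aX(b,a)^2\le\frac1q\|X\|_F^2.\tag{5.2}$$
For implicit $B$, set $\phi(B)=B$. The final bounds in (5.1) and (5.2) still hold.

Using independent sparsifications, define $X_{k+1}=T$ and $X_i=\phi(B_i)X_{i+1}$. By (5.1), $\mathbb E\|X_i\|_F^2\le e\|T\|_F^2$. As $i$ decreases from $k+1$ to $1$, the quantities $\operatorname{tr}(B_1\cdots B_{i-1}X_i)$ form a martingale that starts at the desired trace. Its increments are
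$$\operatorname{tr}\bigl((\phi(B_i)-B_i)\,X_{i+1}B_1\cdots B_{i-1}\bigr).$$
By (5.2), each increment has variance at most $e\|T\|_F^2/q$. Hence $\operatorname{Var}[\operatorname{tr}X_1]\le e\|T\|_F^2$.

Let $g$ be an independent uniform sign vector. Given $X_1$, the value $g^TX_1g$ has mean $\operatorname{tr}X_1$ and variance at most $2\|X_1\|_F^2$. So $g^TX_1g$ is unbiased, with total variance at most $3e\|T\|_F^2\le9N/K$.

We average $K$ pairwise independent copies, each with fresh sparsifications. To construct the sign vectors, give each index $a$ an independent uniform sign $\sigma(a)$ and label $h(a)\in\mathbb F_2^{\log_2K}$, and put
$$g_u(a)=\sigma(a)(-1)^{\langle h(a),u\rangle},\qquad u\in\mathbb F_2^{\log_2K}.$$
For $u\ne u'$, the vectors $g_u$ and $g_{u'}$ are independent and uniform. The average thus has variance at most $9N/K^2$.

For each row $a$, the list $((Sg_u)(a))_u$ is the Walsh–Hadamard transform of the list $(\sum_{h(b)=v}S(a,b)\sigma(b))_v$. All $K$ vectors $Tg_u=Ag_u-Sg_u$ therefore take $\widetilde O(\operatorname{nnz}(S)+K(N+c))$ time. After sampling tables have been built once, applying the remaining factors takes $\widetilde O(q(qN+c))$ time per vector. ∎

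*Proof of Theorem 2.1.* Apply Lemma 5.1 to each implicit factor with failure probability $\rho/(2q)$, and condition on success. Then $\|S_j\|_{\rm abs}\le1$ for all $j$, and the stored matrices have $z'=z+\widetilde O(qNK)$ nonzero entries. Replacing one factor at a time and rotating the traces gives
$$\operatorname{tr}(A_1\cdots A_q)=\operatorname{tr}(S_1\cdots S_q)+\sum_{j\ \text{implicit}}\operatorname{tr}\bigl(A_{j+1}\cdots A_qS_1\cdots S_{j-1}(A_j-S_j)\bigr).$$
Estimate the first term by Lemma 5.2 and the others by Lemma 5.3, all independently. The sum is unbiased, with variance at most $11qN/K^2$. By Chebyshev's inequality, its error is at most $7\sqrt{qN}/K$ with probability at least $3/4$. A median of $O(\log(2/\rho))$ repetitions completes the proof. ∎

## 6. Tree counting bounds

We may assume that $n$ is large and $\varepsilon\ge1/n$. For smaller $\varepsilon$, exact computation is within both runtimes of Theorem 3.1.

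We use two algorithmic results from the literature.

**Solver** [5, 7]. Let $L$ be a connected Eulerian Laplacian with $z$ nonzero entries. Suppose its diagonal entries are $n^{O(1)}$ and $\mathcal E(x)\ge n^{-O(1)}\|x\|^2$ for $x\perp\mathbf 1$. With high probability, we can construct in $\widetilde O(z)$ time a linear map that is within any fixed inverse polynomial of $L^+$ in norm and takes $\widetilde O(z)$ time to apply. (The map consists of a fixed number of Richardson steps, preconditioned by the approximate LU factorization of [7].) Systems that are strictly diagonally dominant by rows or columns, with polynomially bounded integer entries, can also be solved to inverse polynomial accuracy in $\widetilde O(z)$ time.

**Expander decomposition** [23]. Given a simple undirected graph with $z$ edges and $\varphi\in(0,1)$, we can partition the vertices in $O(z\log^4z/\varphi)$ time. With high probability, each part induces a graph of conductance at least $\varphi$, and $O(\varphi z\log^3z)$ edges run between parts.

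The solver gives a linear map $\tilde Y$ close to the matrix $Y$ needed in Corollary 2.2. Suppose $\|Y\Gamma\|\le\delta/2$ and $\|\tilde Y-Y\|\le\xi$, where $\xi\|\Gamma\|\le\delta/2$ and $\delta\le1/2$. Then
$$\begin{gathered}\|\tilde Y\Gamma\|\le\delta,\qquad\|\tilde Y\|_{\rm abs}\le\|Y\|_{\rm abs}+\sqrt N\xi,\\|\log\det(I+\tilde Y\Gamma)-\log\det(I+Y\Gamma)|\le2N\xi\|\Gamma\|.\end{gathered}\tag{6.1}$$
The last inequality follows by differentiating along the segment from $Y$ to $\tilde Y$. We always apply Corollary 2.2 to $\tilde Y$, with $\xi$ a sufficiently small inverse polynomial.

### 6.1. Localization bound

**Proposition 6.1** (Localization). *Let $L$ be a connected Eulerian Laplacian. Let $B$ be any matrix whose rows are multiples of vectors $(e_a-e_b)^T$ with $a\ne b$. If $\|Bx\|^2\le\kappa\,\mathcal E(x)$ for all $x$, then*
$$\|BL^+B^T\|_{\rm abs}\le10\kappa\log(5n).$$

*Proof.* Index the rows of $B$ by $i$, and let $a_i,b_i$ be the endpoints of row $i$. Fix nonnegative unit vectors $u,v$. We must bound $u^T|BL^+B^T|v$. Define
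$$\mu(a)=\frac1n+\sum_{i:\,a\in\{a_i,b_i\}}\bigl(u(i)^2+v(i)^2\bigr),\qquad D=\operatorname{diag}(\mu),\qquad P_s=e^{-sD^{-1}L}D^{-1}.$$
The total mass of $\mu$ is $5$. The matrix $-D^{-1}L$ generates an irreducible Markov chain with stationary distribution $\mu/5$. Therefore $P_s$ has positive entries for $s>0$, and
$$\mu^TP_s=\mathbf 1^T,\qquad P_{2s}=P_sDP_s,\qquad P_s\to\mathbf 1\mathbf 1^T/5$$
at an exponential rate.

For $y\perp\mathbf 1$, integrating $D\frac{d}{ds}P_sy=-LP_sy$ gives $L\int_0^\infty P_sy\,ds=y$. Since $B\mathbf 1=0$, it follows that
$$BL^+B^T=2\int_0^\infty BP_sDP_sB^T\,ds.$$
Consequently,
$$u^T|BL^+B^T|v\le2\sum_a\m(a)\int_0^\infty\alpha_s(a)\beta_s(a)\,ds,\tag{6.2}$$
where $\mathrm{m}=\mu$, $\alpha_s(a)=u^T|BP_se_a|$, and $\beta_s(a)=v^T|BP_s^Te_a|$.

Fix $a$, and put $f=P_se_a$, so that $\mu^Tf=1$. Factor each difference of values of $f$ as a difference of square roots times a sum of square roots. The Cauchy–Schwarz inequality gives
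$$\alpha_s(a)^2\le\sum_iu(i)^2\Bigl(\sqrt{f(a_i)}+\sqrt{f(b_i)}\Bigr)^2\cdot\bigl\|B\sqrt f\bigr\|^2\le2\kappa\,\mathcal E\bigl(\sqrt f\bigr).$$

Next, consider the entropy $\Phi(s)=\sum_b\mu(b)f(b)\log f(b)$. The Eulerian property and the inequality $\log t\ge2(1-t^{-1/2})$ give
$$\begin{aligned}-\Phi'(s)=(\log f)^TLf&=\sum_{b,b'}w(b,b')f(b')\log\frac{f(b')}{f(b)}\\&\ge2\sum_{b,b'}w(b,b')\sqrt{f(b')}\Bigl(\sqrt{f(b')}-\sqrt{f(b)}\Bigr)=2\,\mathcal E\bigl(\sqrt f\bigr).\end{aligned}$$
We have $\Phi(0)=\log(1/\mu(a))\le\log n$ and $\Phi(\infty)=-\log5$. Hence $\int_0^\infty\alpha_s(a)^2ds\le\kappa\log(5n)$.

The same bound holds for $\beta_s(a)$. Indeed, $P_s^T=e^{-sD^{-1}L^T}D^{-1}$, and $L^T$ is an Eulerian Laplacian with the same energy. Apply Cauchy–Schwarz in (6.2) and sum $\mu$ to finish. ∎

### 6.2. Factorization of the sparsification error

The next result expresses the difference between a dense graph and its sparsifier in only $\widetilde O(n)$ coordinates. This is what keeps the number of edges out of the second term of (3.1).

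**Proposition 6.2** (Factorization). *Let $L$ be as in Theorem 3.1 and let $n^{-1}\le\delta\le1/2$. With high probability, in $\widetilde O(m+n/\delta^2)$ time we can construct a connected Eulerian Laplacian $L_0$ and matrices $C\in\mathbb R^{N\times n}$, $\Gamma\in\mathbb R^{N\times N}$ with the following properties.*

1. *$L-L_0=C^T\Gamma C$ and $N=\widetilde O(n)$. Multiplication by $C$ or $C^T$ takes $\widetilde O(n)$ time.*
2. *$L_0$ has $\widetilde O(n/\delta^2)$ nonzero entries and diagonal entries at most $4nW$. Its energy satisfies $\mathcal E_0\ge\mathcal E/2$.*
3. *$\Gamma$ is stored, with $\widetilde O(m+n/\delta^2)$ nonzero entries and $\|\Gamma\|_{\rm abs}\le5$.*
4. *$Y=CL_0^+C^T$ satisfies $\|Y\|_{\rm abs}\le\Lambda_0$ and $\|Y\Gamma\|\le\delta/2$, for a known $\Lambda_0=O(\log^7n)$.*

*Proof.* *Decomposition.* Group the arcs into $O(\log n)$ weight classes $[2^i,2^{i+1})$. Apply expander decomposition to the underlying simple graph of each class, choosing $\varphi=\Theta(\log^{-3}n)$ so that at most half the edges run between parts. Repeat on those edges until at most $n$ remain, and make each remaining edge a separate piece.

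This partitions the arcs into pieces $G_j$. Their vertex sets $V_j$, which exclude isolated vertices, have total size $N=O(n\log^2n)$. Let $d_j(a)$ be the total incoming and outgoing weight of $a$ in $G_j$. Put $D_j=\operatorname{diag}(d_j)$ and $\pi_j=d_j/(\mathbf 1^Td_j)$.

Let $C$ have one row $\sqrt{d_j(a)}\,(e_a-\pi_j)^T$ for each pair $(j,a)$ with $a\in V_j$. Multiplication by $C$ or $C^T$ takes $O(N)$ time. Within a piece, the total arc weights on different edges agree up to a factor of four. Applying Cheeger's inequality to each piece and summing gives
$$\|Cx\|^2\le\kappa\,\mathcal E(x),\qquad\kappa=16/\varphi^2.\tag{6.3}$$
Set $\Lambda_0=40\kappa\log(5n)$ and $\gamma=\delta/(10\Lambda_0)$.

*Sampling.* Fix a piece and drop the subscript $j$. Keep each arc $(a,b)$, of weight $w$, independently with probability
$$p=\min\{1,\ sw(d(a)^{-1}+d(b)^{-1})\},\qquad s=O(\gamma^{-2}\log n),$$
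and give a kept arc the weight $w/p$. The expected number of kept arcs is at most $s|V|$. With high probability, $O(sN)$ arcs are kept over all pieces.

An arc contributes $we_a(e_a-e_b)^T$ to the Laplacian. Multiply its sampling error by $D^{-1/2}$ on both sides and call the result $X_{ab}$. This matrix is zero if $p=1$. Otherwise, it has mean zero, $\|X_{ab}\|\le1/s$, and
$$\mathbb EX_{ab}X_{ab}^T\preceq\frac{w}{s\,d(a)}e_ae_a^T,\qquad\mathbb EX_{ab}^TX_{ab}\preceq\frac wsD^{-1/2}(e_a-e_b)(e_a-e_b)^TD^{-1/2}.$$
Summed over the arcs, both right-hand sides are at most $(2/s)I$. The matrix Bernstein inequality [25, Theorem 1.6] gives
$$\mathbb P\Bigl\{\Bigl\|\sum X_{ab}\Bigr\|>\gamma\Bigr\}\le2n\exp\Bigl(-\frac{s\gamma^2}{4+2\gamma/3}\Bigr).$$
An arc at $a$ with $p<1$ has sampled weight at most $d(a)/s$. By the scalar Bernstein inequality, the incoming and outgoing weights at $a$ each change by at most $\gamma d(a)$. With high probability, these bounds hold for all pieces and vertices.

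*Patching.* Let $y(a)$ be the change in outgoing minus incoming weight at $a$. Then $|y(a)|\le2\gamma d(a)$ and $\sum_ay(a)=0$. Greedily add arcs from vertices with $y<0$ to vertices with $y>0$ until this change is cancelled. This takes at most $|V|$ arcs, and the added weight at $a$ is $|y(a)|$.

Let $L_0$ be the sum of the Laplacians of the patched samples. It is Eulerian, and its diagonal entries are at most $(1+4\gamma)2nW\le4nW$.

Let $\Delta_j$ be the Laplacian of $G_j$ minus that of its patched sample, viewed as a matrix on $V_j$. Define $\Gamma$ to be block diagonal with blocks $D_j^{-1/2}\Delta_jD_j^{-1/2}$. Each $\Delta_j$ has zero row and column sums, so
$$(I-\pi_j\mathbf 1^T)\Delta_j(I-\mathbf 1\pi_j^T)=\Delta_j.$$
Summing over $j$ gives $C^T\Gamma C=L-L_0$.

*Norm bounds.* If a digraph has incident weight at most $t\,d(a)$ at every vertex, the Schur test shows that its Laplacian $L'$ satisfies $\|D^{-1/2}L'D^{-1/2}\|_{\rm abs}\le2t$. The piece, the sample, and the patch satisfy this hypothesis with $t=1$, $1+2\gamma$, and $2\gamma$, respectively. Therefore
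$$\|\Gamma\|\le\gamma+4\gamma=5\gamma,\qquad\|\Gamma\|_{\rm abs}\le4+8\gamma\le5.$$
By (6.3), $|\mathcal E(x)-\mathcal E_0(x)|\le5\gamma\kappa\,\mathcal E(x)\le\mathcal E(x)/2$. In particular, $L_0$ is connected.

Finally, let $B$ have a row $\sqrt{d_j(a)\pi_j(b)}\,(e_a-e_b)^T$ for every $j$ and every ordered pair $a\ne b$ in $V_j$. This matrix is used only in the analysis. It satisfies
$$\|Bx\|^2=2\|Cx\|^2\le4\kappa\,\mathcal E_0(x).$$
Row $(j,a)$ of $C$ is the combination of the rows $(j,a,b)$ of $B$ with coefficients $\sqrt{\pi_j(b)}$. Thus $C=\Pi B$, where $\Pi$ has nonnegative rows with disjoint supports and norms at most one. So $\|\Pi\|_{\rm abs}\le1$, and Proposition 6.1 gives $\|Y\|_{\rm abs}\le\Lambda_0$. It follows that $\|Y\Gamma\|\le5\gamma\Lambda_0=\delta/2$. ∎

### 6.3. Runtime bounds

We first treat sparse graphs. Here the relevant matrices are doubly stochastic, so localization is not needed.

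**Proposition 6.3** (Sparse graphs). *Let $L$ be a connected Eulerian Laplacian with $z$ nonzero entries and diagonal entries at most $4nW$. Suppose $\mathcal E(x)\ge\|x\|^2/(4n^2)$ for $x\perp\mathbf 1$. With high probability, $\log\tau(L)$ can be estimated to additive error $\varepsilon/2$ in time $\widetilde O(zn^{1/2}/\varepsilon)$.*

*Proof.* The eigenvalues $\lambda$ of $L$ on $\mathbf 1^\perp$ satisfy $\operatorname{Re}\lambda\ge1/(4n^2)$ and $|\lambda|\le8nW$. Put
$$t_k=(5/4)^k\,\frac{\varepsilon}{64n^3},$$
and let $J=O(\log n)$ be the first index with $t_J\ge128n^2W/\varepsilon$. The eigenvalue bounds give
$$0\le\log\det(L+t_0I)-\log(t_0n\tau(L))\le\frac\varepsilon{16},\qquad0\le\log\det(L+t_JI)-n\log t_J\le\frac\varepsilon{16}.$$
Define $Q_t=t(L+tI)^{-1}$. Then
$$\log\det(L+t_JI)-\log\det(L+t_0I)=\sum_{k=0}^{J-1}\log\det\bigl(I+\tfrac14Q_{t_k}\bigr).$$

The matrix $Q_t$ is nonnegative, with all row and column sums equal to one. Hence $\|Q_t\|_{\rm abs}\le1$. Moreover, $L+tI$ is a principal submatrix of the Eulerian Laplacian obtained by joining a new vertex to all the others with weight $t$ in both directions. The solver therefore applies $Q_t$ in $\widetilde O(z)$ time.

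Use (6.1) and Corollary 2.2 with $Y=Q_{t_k}/4$, $\Gamma=I$, $\delta=1/2$, $\Lambda=1$, and $\eta=\varepsilon/(4J)$. Choose the solver accuracy so that its total contribution to the error is at most $\varepsilon/8$. The errors sum to at most $\varepsilon/2$. ∎

*Proof of Theorem 3.1.* Let $x\perp\mathbf 1$. Its largest and smallest entries differ by at least $\|x\|/\sqrt n$, and they are joined by a path of fewer than $n$ arcs of weight at least one. Hence $\mathcal E(x)\ge\|x\|^2/(2n^2)$. Proposition 6.3 applied to $L$ gives the runtime $\widetilde O(mn^{1/2}/\varepsilon)$.

To prove (3.1), apply Proposition 6.2 with
$$\delta=\exp\bigl(-\sqrt{\log n\,\log\log n}\bigr).$$
The matrix $L_0$ satisfies the hypotheses of Proposition 6.3. We can thus estimate $\log\tau(L_0)$ to error $\varepsilon/2$ in $\widetilde O(n^{3/2}\delta^{-2}/\varepsilon)$ time.

Both $L$ and $L_0$ act invertibly on $\mathbf 1^\perp$, with determinants $n\tau(L)$ and $n\tau(L_0)$. Sylvester's determinant identity gives
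$$\frac{\tau(L)}{\tau(L_0)}=\det\bigl(I+L_0^+C^T\Gamma C\bigr)=\det(I+Y\Gamma).$$
Estimate the logarithm of the right-hand side using (6.1) and Corollary 2.2. Take $\eta=\varepsilon/4$ and make the solver error at most $\varepsilon/4$. The parameters are
$$N=\widetilde O(n),\qquad c=\widetilde O(n/\delta^2),\qquad\Lambda=O(\log^7n),\qquad r=O\Bigl(\sqrt{\log n/\log\log n}\Bigr).$$
The runtime is $\widetilde O(m+\Lambda^r\delta^{-2}n^{3/2}/\varepsilon)$. Since $\Lambda^r\delta^{-2}=\exp(O(\sqrt{\log n\log\log n}))$, this is (3.1). The sum of the two estimates is within $\varepsilon$ of $\log\tau(L)$. ∎

*Proof of Corollary 3.2.* First suppose the off-diagonal entries of $M$ are nonpositive. Then $M\mathbf 1\ge\mathbf 1$ and $M^{-1}\ge0$ entrywise. Consequently, $M^{-1}\mathbf 1\le\mathbf 1$ and $M^{-1}(a,a)\ge1/M(a,a)$.

Use the solver to find $y$ such that all entries of $M^Ty$ lie in $[1/2,3/2]$. The entries of $y$ then lie between $n^{-O(1)}$ and $3n/2$. The matrix $M'=\operatorname{diag}(y)M$ has positive row and column sums.

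Form a digraph with weights $w(a,b)=-M'(a,b)$ for $a\ne b$, and add a root. Join each vertex to the root with weight equal to its row sum, and join the root to each vertex with weight equal to its column sum. This digraph is connected and Eulerian, and its weights have polynomially bounded ratios. Its tree count is $\det M'=\det M\prod_ay(a)$. Rescale the weights and apply Theorem 3.1.

For general signs, we use the standard double cover [8]. Write $M=D-A_++A_-$, where $D$ is diagonal and $A_\pm$ are nonnegative with zero diagonals and disjoint supports. Then
$$\det\begin{pmatrix}D-A_+&-A_-\\-A_-&D-A_+\end{pmatrix}=\det(D-A_+-A_-)\cdot\det M .$$
The first case applies to the block matrix and to $D-A_+-A_-$. Estimate both log-determinants to error $\varepsilon/2$ and subtract. ∎

## Conclusion

Sparsified trace estimation computes the large entries of a matrix product explicitly and samples the rest without bias. Its error decays as $1/K$ whenever the absolute values of the factors are contractions. Combined with a localization bound for Eulerian digraphs, it counts spanning trees and arborescences in $\widetilde O(m)+n^{3/2+o(1)}/\varepsilon$ time, with no assumption on expansion.

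We have not proved that the exponent $3/2$ is optimal, and the subpolynomial factor in (3.1) may be removable. Our results also do not cover arbitrary non-Eulerian digraphs, whose stationary probabilities can be exponentially small.

## References

[1] R. P. Barry and R. K. Pace, *Monte Carlo estimates of the log determinant of large sparse matrices*, Linear Algebra Appl., 289 (1999).

[2] M. Charikar, K. Chen, and M. Farach-Colton, *Finding frequent items in data streams*, Theoret. Comput. Sci., 312 (2004).

[3] X. Chen, Z. Chen, K. Liu, and X. Zhang, *Subquadratic counting via perfect marginal sampling*, arXiv:2604.02235, 2026.

[4] T. Chu, Y. Gao, R. Peng, S. Sachdeva, S. Sawlani, and J. Wang, *Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions*, FOCS, 2018.

[5] M. B. Cohen, J. Kelner, J. Peebles, R. Peng, A. Sidford, and A. Vladu, *Faster algorithms for computing the stationary distribution, simulating random walks, and more*, FOCS, 2016.

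[6] M. B. Cohen, J. Kelner, J. Peebles, R. Peng, A. B. Rao, A. Sidford, and A. Vladu, *Almost-linear-time algorithms for Markov chains and new spectral primitives for directed graphs*, STOC, 2017.

[7] M. B. Cohen, J. Kelner, R. Kyng, J. Peebles, R. Peng, A. B. Rao, and A. Sidford, *Solving directed Laplacian systems in nearly-linear time through sparse LU factorizations*, FOCS, 2018.

[8] K. D. Gremban, *Combinatorial preconditioners for sparse, symmetric, diagonally dominant linear systems*, PhD thesis, Carnegie Mellon University, 1996.

[9] G. Cormode and S. Muthukrishnan, *What's hot and what's not: Tracking most frequent items dynamically*, ACM Trans. Database Syst., 30 (2005).

[10] D. Durfee, J. Peebles, R. Peng, and A. B. Rao, *Determinant-preserving sparsification of SDDM matrices with applications to counting and sampling spanning trees*, FOCS, 2017.

[11] R. V. Dwaraknath, I. Karmarkar, and A. Sidford, *Towards optimal effective resistance estimation*, NeurIPS, 2023.

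[12] W. Feng and C. Jin, *Approximately counting knapsack solutions in subquadratic time*, arXiv:2410.22267, 2024.

[13] O. Goldreich and L. A. Levin, *A hard-core predicate for all one-way functions*, STOC, 1989.

[14] O. Gurel-Gurevich, A. Nachmias, and S. Sachdeva, *A tight bound on localization of electrical flows*, preprint, 2026.

[15] N. Hajlasz, C. Musco, J. Weare, and R. J. Webber, *Dimension-independent eigenvalue approximation for sparse matrices*, arXiv:2610.14620, 2026.

[16] T. Hunter, A. El Alaoui, and A. Bayen, *Computing the log-determinant of symmetric, diagonally dominant matrices in near-linear time*, preprint, 2014.

[17] M. F. Hutchinson, *A stochastic estimator of the trace of the influence matrix for Laplacian smoothing splines*, Comm. Statist. Simulation Comput., 18 (1989).

[18] L. Li and S. Sachdeva, *A new approach to estimating effective resistances and counting spanning trees in expander graphs*, SODA, 2023.

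[19] L.-H. Lim and J. Weare, *Fast randomized iteration: Diffusion Monte Carlo through the lens of numerical linear algebra*, SIAM Rev., 59 (2017).

[20] Y. P. Liu, R. Peng, and J. Yang, *Approximate spanning tree counting from uncorrelated edge sets*, preprint, 2025.

[21] P. Lofgren, S. Banerjee, and A. Goel, *Personalized PageRank estimation and search: A bidirectional approach*, WSDM, 2016.

[22] R. A. Meyer, C. Musco, C. Musco, and D. P. Woodruff, *Hutch++: Optimal stochastic trace estimation*, SOSA, 2021.

[23] T. Saranurak and D. Wang, *Expander decomposition and pruning: Faster, stronger, and simpler*, SODA, 2019.

[24] A. Schild, S. Rao, and N. Srivastava, *Localization of electrical flows*, SODA, 2018.

[25] J. A. Tropp, *User-friendly tail bounds for sums of random matrices*, Found. Comput. Math., 12 (2012).

[26] J. Weare and R. J. Webber, *Randomly sparsified Richardson iteration: A dimension-independent sparse linear solver*, arXiv:2309.17270, 2023.
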